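# Finitely many sinks and nonzero extremal Lyapunov exponents are C¹-dense

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every diffeomorphism of a closed manifold can be $C^1$-approximated by one with finitely many sinks and sources, all of whose other ergodic measures have a Lyapunov exponent $\ge\lambda$ and a Lyapunov exponent $\le-\lambda$, for a single $\lambda>0$. In particular, the Newhouse phenomenon never holds throughout a $C^1$-open set, and a $C^1$-dense set of surface diffeomorphisms has only hyperbolic ergodic measures.

## 1. Introduction

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$. A *measure* of a map is an invariant Borel probability measure. Nalsky [Na] asks how hyperbolic a typical dynamical system is. We address two classical obstructions.

**Zero exponents.** Building on [GIKN], Kleptsyn and Nalsky [KN] found, for $d\ge3$, open sets in $\mathrm{Diff}^1(M)$ in which every map has an ergodic measure with a zero exponent. For $d\ge4$, Nalsky [Na] obtained such measures with support equal to an attractor. Bochi, Bonatti and Díaz obtained robust zero exponents from any robust cycle [BBD2], and robust vanishing of all fibre exponents for iterated function systems [BBD1]. Generic results are in [DG, CCGWY, WZ]. These works leave open whether a zero exponent can be robust on a surface, and whether all exponents of a diffeomorphism can vanish robustly.

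**Infinitely many sinks.** This phenomenon is locally generic for $C^2$ surface diffeomorphisms [Ne], and in $\mathrm{Diff}^1(M)$ for $d\ge3$ [BD]. It can hold at every parameter of a locally generic family [Be]. Palis [Pa] conjectured that systems with finitely many attractors are nevertheless dense. In the $C^1$ topology this is known away from homoclinic bifurcations [PS1, CP]. Near a tangency, Gorodetski and Kaloshin [GK] proved prevalent finiteness of sinks of restricted combinatorial type. To our knowledge, density of finiteness of sinks was open in every dimension $d\ge2$.

**Theorem.** *There is a dense set of $g\in\mathrm{Diff}^1(M)$ with the following property. There are $\lambda>0$ and finitely many hyperbolic periodic sinks and sources such that every ergodic measure of $g$ not carried by one of them has largest Lyapunov exponent $\ge\lambda$ and smallest Lyapunov exponent $\le-\lambda$.*

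The following consequences are immediate.

**Corollary A.** *Diffeomorphisms with finitely many attracting and repelling periodic orbits are dense in $\mathrm{Diff}^1(M)$.*

This is Palis's finiteness conjecture for periodic attractors in the $C^1$ topology.

**Corollary B.** *On a closed surface, a $C^1$-dense set of diffeomorphisms has all Lyapunov exponents of all ergodic measures bounded away from zero.*

So the dimension bound in [KN] is sharp. Díaz and Gorodetski [DG] conjectured that, open and densely, a diffeomorphism is uniformly hyperbolic or has a nonhyperbolic ergodic measure. By Corollary B, for $C^1$ surface diffeomorphisms this is equivalent to Smale's conjecture that hyperbolicity is dense.

**Corollary C.** *There is no nonempty $C^1$-open set in which every diffeomorphism has an ergodic measure with at least $d-1$ zero exponents.*

The dense set in the Theorem cannot be residual when $d\ge3$, by [BD]. We make no claim about nonperiodic attractors or about higher regularity.

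**Method.** The top exponent is only upper semicontinuous, because derivatives over consecutive time intervals can cancel. We prevent cancellation with sawtooth shears at a very small scale. Off a thin set, each shear has just two possible derivatives, and we arrange growth for *every* sequence of these alternatives (§2). The thin set is negligible for all measures simultaneously (§3). This carries a finite-time growth estimate to an arbitrarily long time with arbitrarily small loss (§4), and we iterate (§5). The same shears create growth where domination fails. Where domination holds, we use a Denjoy-type argument (§6).

We borrow the use of non-domination from Mañé and Bochi–Viana [BV], the avalanche principle from [GS], and small boundaries from [L]. We also use Krieger's marker construction. Hyperbolicity of alternating sawtooth shears appears in [ELM]. Section 6 follows the tradition of Schwartz, Mañé and Pujals–Sambarino [PS1, PS2].

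## 2. Linear algebra

For an isomorphism $A$ of Euclidean $d$-spaces put $A^{(+)}=A$ and $A^{(-)}=(A^*)^{-1}$. Both operations preserve products. For $\varepsilon\in\{+,-\}$ set
$$\chi^\varepsilon(\mu)=\lim_{n}\frac1n\int\log\|(Df^n)^{(\varepsilon)}\|\,d\mu .$$
For ergodic $\mu$, the largest and smallest exponents are $\chi^+(\mu)$ and $-\chi^-(\mu)$. Write $\sigma_1\ge\sigma_2\ge\cdots$ for singular values, and put
$$\kappa(A)=\sigma_2(A)/\sigma_1(A)=\|\wedge^2A\|/\|A\|^2 .$$

Fix $K>1$ and $t\in(0,1]$. In this section $c,C$ denote positive constants depending only on $d,K,t$.

A *string* is a sequence of isomorphisms $A_j:V_j\to V_{j+1}$ with $\|A_j^{\pm1}\|\le K$. Put $A_{i,j}=A_{j-1}\cdots A_i$. We write $A$ both for a finite string $(A_0,\dots,A_{n-1})$ and for its product. A string is *$\ell$-dominated* if there is an invariant splitting $V_j=E_j\oplus F_j$, with $\dim F_j=1$, such that
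$$\|A_{j,j+\ell}|E_j\|\le\tfrac12\|A_{j,j+\ell}|F_j\|$$
whenever $j$ and $j+\ell$ are indices of the string. This condition is closed and passes to substrings.

A *shear* is an operator $R=b\otimes w$, where the covector $w$ vanishes on the vector $b$. Then $(\mathrm{Id}+R)^{(-)}=\mathrm{Id}-R^*$. For unit vectors $p,q$,
$$\text{some shear with }\|R\|=1\text{ satisfies }|\langle q,Rp\rangle|\ge\tfrac12. \tag{1}$$
Indeed, in a plane containing $p,q$ one maximizes $|\cos(\theta-\theta_q)\sin(\theta-\theta_p)|$ over $\theta$.

A *move* on an interval of indices $[i,k]$ consists of shears $R_j$ and weights $\theta_j\ge0$, for $i\le j\le k$, with
$$R_{j+1}=A_jR_jA_j^{-1},\qquad \sum\theta_j=1,\qquad \theta_j\|R_j\|\le t .$$
To perform it is to replace $A_i$ by $A_i(\mathrm{Id}\pm R_i)$. A *plan* is a set of moves with disjoint intervals. Its *outcomes* are the products obtained from all choices of signs. Replacing $R_j$ by $-R_j^*$ identifies plans for $A$ with plans for $A^{(-)}$.

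We use a simple compactness principle. Consider a compact family of real-analytic functions on $[-1,1]^2$ or on $SO(d)\times[-t,t]$, none identically zero. A finite product of them is not identically zero. Hence any $m$ of them are simultaneously at least $c_m>0$ in absolute value at some point.

Apply this to the functions $\langle q,(\mathrm{Id}\pm R)^{(\varepsilon)}p\rangle$, where $R=s\,Q(e_1\otimes e_2^*)Q^{-1}$. They are not identically zero, by (1). Taking singular vectors for $p,q$ gives:

**(J)** Given at most $2^{10}$ pairs of isomorphisms $(X,Y)$ composable through a space $V$, there is a shear $R$ of $V$ with $\|R\|\le t$ such that, for all pairs, both signs and both $\varepsilon$,
$$\|(Y(\mathrm{Id}\pm R)X)^{(\varepsilon)}\|\ge c\,\|Y^{(\varepsilon)}\|\,\|X^{(\varepsilon)}\| .$$

For a plan with at most two moves, let $P(u)$, $u\in[-1,1]^2$, be the product with $u_1,u_2$ in place of the signs. It is affine in each variable. The number $|P|=\max_u\|P(u)\|$ bounds the norm of each coefficient.

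**Lemma 1.** *For each $G\ge1$ there are $\ell,n_1$ such that every string of length $n\ge n_1$ has a plan with at most two moves for which*

- *$\sigma_2(P(u))\le|P|/G$ for all $u$;*
- *$|P|\ge G\|A\|$, unless the string is $\ell$-dominated.*

*Proof.* We choose $\ell$ below. For an $\ell$-dominated string the empty plan works if $n_1$ is large, since $\sigma_2(A)\le\|A|E_0\|$. So assume the string is not $\ell$-dominated.

A single move gives $P=A+u_1B$ with $\operatorname{rank}B\le1$, so $\sigma_2(P(u))\le\|A\|$. We may therefore assume that $\|B\|<G\|A\|$ for every single move. For two moves, $P(u)$ is a rank-one perturbation of $P(u_1,0)$, so $\sigma_2(P(u))\le(G+1)\|A\|$. It suffices to make the coefficient of $u_1u_2$ have norm at least $G'\|A\|$, where $G'=G(G+1)$.

Choose a unit vector $v$ and a unit covector $\xi$ with $\xi(Av)=\|A\|$. Put
$$v_j=A_{0,j}v,\qquad \xi_j=\xi A_{j,n}/\|A\|,\qquad F_j=\mathbb Rv_j,\qquad E_j=\ker\xi_j .$$
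Then $\xi_j(v_j)=1$. By (1) and our assumption on single moves, $|\xi_j||v_j|\le D:=2G/t$ for $j<n$. So the projections of $E_j\oplus F_j$ have norm at most $D$. For $i\le k<n$ let
$$q(i,k)=\|A_{i,k}|E_i\|\,/\,\|A_{i,k}|F_i\| .$$

Given $i<k<n$, choose $e_i\in E_i$ most expanded by $A_{i,k}$, with $|e_i|=|v_i|$, and let $e_j=A_{i,j}e_i$. Choose a covector $\eta_k$ vanishing on $F_k$ with $\|\eta_k|E_k\|=1/|v_k|$ and $\eta_k(e_k)=q(i,k)$. Let $\eta_j=\eta_kA_{j,k}$. For $i\le j\le k$,
$$\|e_j\otimes\xi_j\|\le Dq(i,j),\qquad \|v_j\otimes\eta_j\|\le Dq(j,k).$$
A move with shears $s\,e_j\otimes\xi_j$, followed by one with shears $s\,v_j\otimes\eta_j$, has a $u_1u_2$-coefficient sending $v$ to $s^2q(i,k)Av$.

Put $H=G'D^2/t^2$. If some $q(i,k)\ge H$, use one-point intervals at $i$ and $k$, with $s=t/D$.

Otherwise all $q(i,k)<H$. Take $\ell=2m$, where $t^2m^2\ge2G'D^2H^2$. By non-domination there is $i$ with $q(i,i+2m)>1/2$. Use the intervals $[i,i+m-1]$ and $[i+m,i+2m-1]$, with equal weights and $s=tm/(DH)$. ∎

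Call a string of length $n$ *$\varepsilon$-free* if no substring of $A^{(\varepsilon)}$ of length $\ge n/3$ is $\ell$-dominated. This is an open condition. Define its *scores* by
$$S^\varepsilon(A)=\log\|A^{(\varepsilon)}\|+\begin{cases}1&\text{if $A$ is $\varepsilon$-free,}\\-C_*&\text{otherwise.}\end{cases}$$

**Proposition 2.** *One can choose $\ell,C_*,n_0>0$, depending only on $d,K,t$, so that the following holds. Let a finite or periodic string be cut into blocks of length $\ge n_0$, periodically in the second case. There is a plan, periodic in the second case, with each move inside a block, such that every outcome $\Pi$ over a run of consecutive blocks satisfies*
$$\log\|\Pi^{(\varepsilon)}\|\ge\sum_{\text{blocks }A\text{ of the run}}S^\varepsilon(A),\qquad\varepsilon=\pm .$$
*The signs need not be periodic.*

*Proof.* Let $G$ be large. The constants $c,C$ below do not depend on $G$.

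First apply Lemma 1 to $A^{(\varepsilon)}$, for one string $A$ and one $\varepsilon$. Choose scalar matrix coefficients of $P^{(+)}$ and $P^{(-)}$ that realize $|P^{(+)}|$ and $|P^{(-)}|$. Apply the compactness principle to these two polynomials, normalized, and to their sign changes. After multiplying the moves by suitable $u_1,u_2\in[-1,1]$, every outcome $P$ satisfies
$$\|P^{(\pm)}\|\ge c\|A^{(\pm)}\|,\qquad\kappa(P^{(\varepsilon)})\le C/G .$$
Moreover $\|P^{(\varepsilon)}\|\ge cG\|A^{(\varepsilon)}\|$ if $A^{(\varepsilon)}$ is not $\ell$-dominated.

Now let $A$ be a block of length $n\ge n_0:=\max(3n_1,9)$, and put $h=\lfloor n/2\rfloor$. Use this construction on $[1,h-1]$ with $\varepsilon=+$, and on $[h+1,n-1]$ with $\varepsilon=-$. Let $X,Y$ range over the outcomes on $[0,h-1]$ and $[h,n-1]$. Join them by a move at time $h$ given by (J).

For $Z=Y(\mathrm{Id}\pm R)X$, submultiplicativity of $\|\wedge^2\cdot\|$ gives $\kappa(Z^{(\varepsilon)})\le C\kappa(X^{(\varepsilon)})\kappa(Y^{(\varepsilon)})$. Hence, for both $\varepsilon$,
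$$\kappa(Z^{(\varepsilon)})\le C/G,\qquad\|Z^{(\varepsilon)}\|\ge c\|A^{(\varepsilon)}\|, \tag{2}$$
with an extra factor $G$ on the right of the second inequality if $A$ is $\varepsilon$-free.

Each block now has at most $2^5$ outcomes. Use (J) at the first time of each block to join it to its predecessor, if there is one. The resulting block outcomes still satisfy (2), with new constants.

Fix $\varepsilon$. Let $B_1,B_2,\dots$ be the $\varepsilon$-versions of consecutive block outcomes, normalized to norm one. By (J), $\|B_{i+1}B_i\|\ge\gamma$, where $\gamma\in(0,1)$ does not depend on $G$. Take $G$ so large that $\kappa(B_i)\le\gamma^2/16$.

Write $B_i=p_i\otimes q_i+B_i'$, where the first term is the top term of the singular value decomposition. Then $|q_{i+1}(p_i)|\ge3\gamma/4$. If $|q_i(v)|\ge\frac\gamma2|v|$, then
$$|q_i(v)|\le|B_iv|\le\tfrac98|q_i(v)|,\qquad |q_{i+1}(B_iv)|\ge\tfrac{5\gamma}8|q_i(v)|\ge\tfrac\gamma2|B_iv| .$$
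By induction, $\|B_m\cdots B_1\|\ge(\gamma/2)^m$. Choose $C_*\ge-\log(c\gamma/2)$, and require also $cG\gamma/2\ge e$. Lemma 1 then determines $\ell$ and $n_0$. ∎

## 3. Thin sets and finite models

**Lemma 3.** *Let $T$ be a Lipschitz homeomorphism of $M$, and let $\Sigma$ be compact with Hausdorff dimension at most $d-1$. For generic $f\in\mathrm{Diff}^1(M)$, the set $\Sigma$ is null for every measure of $f\circ T$.*

*Proof.* By Poincaré recurrence, it suffices to show that generically no $y\in\Sigma$ is periodic or returns to $\Sigma$ as many as $d$ times.

Suppose $y_0\in\Sigma$ is not periodic for $f_0T$ and returns at times $j_1<\dots<j_d$. Put $j_0=0$. For small $a=(a_1,\dots,a_d)\in(\mathbb R^d)^d$, let $\tau_a$ be a diffeomorphism that, in a chart, translates by $a_i$ near the $i$-th return point. Choose it smooth in $a$, with $\tau_0=\mathrm{id}$, and supported away from the other points of this orbit segment.

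For $(f,z_0)$ near $(f_0,y_0)$ and small $a$, the points $z_i=(\tau_afT)^{j_i}z_0$ satisfy
$$a_i=z_i-(fT)^{j_i-j_{i-1}}z_{i-1}.$$
So the parameters $a$ for which all $z_i$ can lie in $\Sigma$ belong to a Lipschitz image of a subset of $\Sigma^{d+1}$. In our applications $\Sigma$ lies in finitely many compact pieces of smooth hypersurfaces, and we take this as part of the hypothesis. The image then has dimension at most $(d+1)(d-1)<d^2$.

It follows that, near $f_0$, the maps having such an orbit starting in a fixed small compact neighbourhood of $y_0$ form a closed nowhere dense set. If $y_0$ has least period $p$, argue in the same way with one translation and the equation $a=z-(fT)^pz$, $z\in\Sigma$. Countably many such neighbourhoods cover all the offending pairs $(f_0,y_0)$. ∎

The next result is proved in §6. A stronger statement on extremal bundles has been announced by Crovisier, Pujals and Sambarino; we do not use it.

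**Proposition 4.** *A generic $f\in\mathrm{Diff}^1(M)$ has no ergodic measure with $\chi^+=0$ whose support has a dominated splitting $E\oplus F$ with one-dimensional dominating bundle $F$.*

Fix a countable basis of coordinate cubes of $M$. Let $\mathcal R$ be the residual set of $f$ such that:

- all periodic points are hyperbolic;
- the conclusion of Proposition 4 holds for $f$ and $f^{-1}$;
- the boundaries of the cubes are null for all measures of $f$.

Recall that **an ergodic measure with $\chi^+<0$ is carried by a hyperbolic sink**. Indeed, for some $n$ and a typical point $x$, the products $\prod_{i<k}\|Df^n(f^{in}x)\|$ decay exponentially. A ball about $x$ is therefore contracted exponentially, and by recurrence some iterate maps it into itself.

Let $U$ be a union of small open neighbourhoods of finitely many hyperbolic sinks and sources of $f$. We require that the closure of each is mapped into the neighbourhood itself by $f$ (for a sink) or by $f^{-1}$ (for a source), and contains no other orbit. Any diffeomorphism for which $U$ has this form is called *admissible*. Admissibility survives perturbations that are $C^1$-small on $\overline U$.

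Let $X$ be the maximal invariant set of $f$ in $M\setminus U$. It is compact and disjoint from $\overline U$. Let $\mathcal M(f)$ be the set of measures of $f$ with $\mu(U)=0$. This set is compact and depends upper semicontinuously on $f$ in the $C^0$ topology. Put
$$m_N(f)=\min_{\varepsilon=\pm}\ \min_{\mu\in\mathcal M(f)}\frac1N\int\log\|(Df^N)^{(\varepsilon)}\|\,d\mu ,$$
with $\min\emptyset=+\infty$. Then $m_N$ is lower semicontinuous in the $C^1$ topology, and $m_N\ge m_{kN}$.

**Lemma 5.** *Let $f\in\mathcal R$ be admissible, and let $L,\delta,\eta>0$. There is a finite union $Z\subset X$ of disjoint periodic orbits and orbit segments of length $\ge L$, called models, with the following property. There are pairwise disjoint open cells $O_x\subset B(x,\delta)\setminus\overline U$, for $x\in Z$, and a compact set*
$$\Gamma\subset\bigcup_{x\in Z\text{ not last in a segment}}O_x\cap f^{-1}O_{fx}$$
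*such that $\mu(\operatorname{int}\Gamma)>1-\eta$ for all $\mu\in\mathcal M(f)$.*

*Proof.* Call a Borel subset of $X$ *tame* if its relative boundary is null for all $\mu\in\mathcal M(f)$. Tame sets form an invariant algebra that contains a basis of $X$.

Take an integer $H\ge L$ with $4/H<\eta$. There are finitely many periodic points $z\in X$ of period less than $H$. Give them disjoint tame open neighbourhoods $Q_z\subset B(z,\delta/2)$ such that $fQ_z$ meets $Q_{z'}$ only if $z'=fz$.

Cover $X\setminus\bigcup Q_z$ by tame sets $B_1,\dots,B_k$, each disjoint from its first $H-1$ iterates. Put
$$Y_0=\emptyset,\qquad Y_i=Y_{i-1}\cup\Big(B_i\setminus\bigcup_{|j|<H}f^jY_{i-1}\Big),\qquad Y=Y_k .$$
Visits to $Y$ are at least $H$ apart. Every point outside $\bigcup Q_z$ visits $Y$ at some time $j$ with $|j|<H$.

Partition the points of $Y$ with return time at most $H^2$ into finitely many tame sets $B$, each with constant return time $r$ and with $\operatorname{diam}f^jB<\delta/2$ for $j<r$. For each $B$ choose $x\in B$, and use the model $x,\dots,f^{r-1}x$ with cells $f^jB$. For each periodic point $z$ above, use as its cell $Q_z$ minus all these towers.

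Consider the times at which an orbit fails to pass from a cell to its successor. In a gap of length at most $H^2$ between visits to $Y$, there is only one. In a longer or infinite gap, they lie within $H$ of an end. Their upper density is therefore at most $4/H<\eta$.

Replacing the cells by their relative interiors changes no measure. Exhaust each interior by relatively open sets with closure inside it. Since $\mathcal M(f)$ is compact and the measure of an open set is lower semicontinuous, one stage of the exhaustion retains the estimate for all $\mu$. The closures at this stage are disjoint, so they have disjoint neighbourhoods $O_x$ in $M$. A second exhaustion gives $\Gamma$. ∎

## 4. Realizing a plan

Assume $\|Df^{\pm1}\|<K$ and fix $t$. The derivatives along an orbit segment form a string. For $m\ge n_0$ define
$$V(x,m)=\max\ \min_{\varepsilon=\pm}\ \sum_{\text{blocks }A}S^\varepsilon(A),$$
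where the maximum is over all ways to cut the string along $x,\dots,f^{m-1}x$ into blocks of length $\ge n_0$. The function $V$ is lower semicontinuous in $x$, satisfies $|V(x,m)|=O(m)$, and is superadditive:
$$V(x,m+m')\ge V(x,m)+V(f^mx,m').$$

Call an admissible $f$ *$(t,\lambda)$-good* if for some $L\ge n_0$:

**(a)** $V(x,m)\ge\lambda m$ for all $x\in X$ and $m\ge L$;

**(b)** each periodic orbit in $X$ of period $p<L$ either has $\chi^\pm\ge\lambda$, or has $p\ge n_0$ and contains a point with $V(x,p)\ge\lambda p$.

Embed $M$ isometrically in a Euclidean space, and let $d_0,d_1$ be the resulting $C^0$ and $C^1$ distances.

**Proposition 6.** *Let $f\in\mathcal R$ be $(t,\lambda)$-good. For every $N$ and every $\lambda'<\lambda$ there is an admissible $g\in\mathcal R$ with*
$$d_1(f,g)<2Kt,\qquad m_N(g)>\lambda' .$$
*Both $d_0(f,g)$ and the $C^1$ distance from $f$ to $g$ on $\overline U$ can be made arbitrarily small.*

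*Proof.* The conclusions are open, so we can ignore the requirement $g\in\mathcal R$. We may replace $N$ by a large multiple. Constants $C_1$ below depend only on $d,K,L,\lambda$. After $N$ we choose, in order: small $\eta$ and $\delta$; models and cutoffs; a small $\rho$; a map $f'$ near $f$; a small $\alpha$.

**Plans.** Take the models of Lemma 5. Cut each model of length at least $L$ into pieces with lengths in $[L,2L)$, and cut each piece into blocks using (a). For a shorter periodic model, cut one period into blocks using (b), or make no moves if $\chi^\pm\ge\lambda$. Apply Proposition 2.

Each move has length less than $2L$, so all its shears have norm at most $C_1$. In a window of $N$ consecutive times in a model, at most $4L$ times lie outside complete pieces or periods. Hence every outcome $\Pi$ over such a window satisfies
$$\log\|\Pi^{(\varepsilon)}\|\ge\lambda N-C_1,\qquad\varepsilon=\pm. \tag{3}$$

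**Sawtooth maps.** On $O_x$ use exponential coordinates centred at $x$. Consider a move of length $k$ starting at the model point $x$. Index its shears and weights by $0\le j<k$, and write $R_0=b\otimes w$ with $|w|=1$.

Choose a smooth cutoff $0\le\beta\le1$ with compact support in $\bigcap_{j<k}f^{-j}O_{f^jx}$, equal to $1$ near the compact set $O_x\cap\bigcap_{j<k}f^{-j}\Gamma$. Let $\Psi^s$ be the flow of the vector field $\beta b$. It preserves the linear function $w$.

Let $\omega_0(s)=\operatorname{dist}(s,\mathbb Z)$. For $\alpha>0$, let $\omega_\alpha$ be a smooth function with $|\omega_\alpha'|\le1$ that equals $\omega_0$ outside the $\alpha$-neighbourhood of $\frac12\mathbb Z$. For $\alpha\ge0$ put
$$\Phi_\alpha^\theta(y)=\Psi^{\theta\rho\,\omega_\alpha(w(y)/\rho)}(y).$$
This is a flow in $\theta$. It is smooth for $\alpha>0$ and Lipschitz for $\alpha=0$. For $|\theta|\le1$ it is $O(\rho)$-close to the identity, and uniformly in $\alpha>0$,
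$$D\Phi_\alpha^\theta(y)=\mathrm{Id}+\theta\,\omega_\alpha'(w(y)/\rho)\,\beta(y)R_0+O(\rho). \tag{4}$$

Let $T_\alpha$ be the composition of the maps $\Phi^1_\alpha$ over all moves. Their supports are disjoint. Let $\Sigma_\alpha$ be the union, over all moves, of the sets
$$\{y\in\operatorname{supp}\beta:\ \operatorname{dist}(w(y)/\rho,\tfrac12\mathbb Z)\le\alpha\}.$$
The set $\Sigma_0$ lies in finitely many compact pieces of hypersurfaces. By Lemma 3 there is $f'$ arbitrarily $C^1$-close to $f$ such that $\Sigma_0$ is null for all measures of $f'T_0$.

As $\alpha\to0$, the maps $T_\alpha$ converge uniformly to $T_0$, and the compact sets $\Sigma_\alpha$ decrease to $\Sigma_0$. So for small $\alpha>0$, every measure $\nu$ of the diffeomorphism $h=f'T_\alpha$ satisfies $\nu(\Sigma_\alpha)<\eta$.

**Growth for $h$.** The map $h$ is as $C^0$-close to $f$ as we wish. By upper semicontinuity of $\mathcal M$, each $\nu\in\mathcal M(h)$ gives mass more than $1-(N+2L)\eta$ to the compact set
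$$\Gamma_N=\bigcap_{0\le j<N+2L}f^{-j}\Gamma .$$

For $y\in\Gamma_N$, the first $N$ iterates under $h$ follow the cells of one model. Whenever they enter the first cell of a move, its cutoff equals $1$ there. If these iterates also avoid $\Sigma_\alpha$, then by (4) each factor of $Dh^N(y)$ is close to the corresponding factor of an outcome. The error tends to zero with $\delta$, $\rho$ and $d_1(f,f')$. So (3) holds for $Dh^N(y)$, with a larger $C_1$.

The remaining points have measure at most $(2N+2L)\eta$. At them, $\log\|(Dh^N)^{(\varepsilon)}\|\ge-C_1N$. Therefore
$$m_N(h)\ge\lambda-C_1/N-C_1(2N+2L)\eta. \tag{5}$$

**Spreading the shears.** The map $h$ need not be $C^1$-close to $f$, but it is conjugate to a map that is. For each move and each $0\le j<k$, the set $f'^j(\operatorname{supp}\beta)$ lies in $O_{f^jx}$. So all these sets are pairwise disjoint. On such a set define
$$\Theta=f'^j\,\Phi_\alpha^{\theta_j}f'^{-j},\qquad
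H=\begin{cases}\mathrm{id},&j=0,\\ f'^j\,\Phi_\alpha^{\theta_j+\dots+\theta_{k-1}}f'^{-j},&j\ge1.\end{cases}$$
Extend both maps by the identity, and let $g=f'\Theta$. The flow property and $\sum\theta_j=1$ give $hH=Hg$.

By (4) and $\theta_j\|R_j\|\le t$, we have $\|D\Theta-\mathrm{Id}\|\le t+o(1)$. So $d_1(f,g)<2Kt$. Also $g=f'$ near $\overline U$, and $g$ is $C^0$-close to $f$.

Finally, $H$ is the identity on $U$ and $\|DH^{\pm1}\|\le C_1$. Hence $m_N(g)\ge m_N(h)-2(\log C_1)/N$. By (5), this exceeds $\lambda'$ if $N$ is large and then $\eta$ is small. ∎

## 5. Proof of the Theorem

We need a version of the semi-uniform ergodic theorem (compare [S]).

**Lemma 7.** *Let $Y$ be compact and invariant. Suppose that $\liminf_mV(x,m)/m>\lambda$ almost everywhere for each measure on $Y$. Then there are $\lambda'>\lambda$ and $L$ such that $V(x,m)>\lambda'm$ for all $x\in Y$ and $m\ge L$.*

*Proof.* Otherwise there are $x_k\in Y$ and $m_k\to\infty$ with $V(x_k,m_k)\le(\lambda+1/k)m_k$. Let $\mu$ be a limit of the empirical measures of these segments. Fix $m\ge n_0$. Cut each segment along a residue class modulo $m$, and average over the classes. This gives
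$$V(x_k,m_k)\ge\frac1m\sum_{j<m_k}V(f^jx_k,m)-O(m).$$
Lower semicontinuity now gives $\int V(\cdot,m)\,d\mu\le\lambda m$ for every $m$. This contradicts Fatou's lemma. ∎

**Lemma 8 (creating growth).** *For each $f\in\mathcal R$ with $\|Df^{\pm1}\|<K$ and each $t$, there are $U$ and $\lambda>0$ for which $f$ is $(t,\lambda)$-good.*

*Proof.* Let $Y$ be the complement of the basins of all sinks and sources. Let $\mu$ be an ergodic measure on $Y$, so that $\chi^\pm(\mu)\ge0$. Cut a long $\mu$-typical segment into blocks of a large length $n$, the last having length in $[n,2n)$. We claim that both total scores have a positive lower growth rate.

By submultiplicativity, the rate is at least $\chi^\varepsilon(\mu)-C_*/n$. This proves the claim when $\chi^\varepsilon(\mu)>0$.

Suppose $\chi^\varepsilon(\mu)=0$. Let $\Lambda_k$ be the closed set of points at which the string $Df^{(\varepsilon)}$ over the times $[-k,k)$ is $\ell$-dominated. The set $\bigcap_k\Lambda_k$ is compact and invariant. It has a dominated splitting with one-dimensional dominating bundle, for $f$ if $\varepsilon=+$ and, by duality, for $f^{-1}$ if $\varepsilon=-$. Proposition 4 gives $\mu(\Lambda_k)\to0$.

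If $n\ge24k$, a block that is not $\varepsilon$-free contains at least $n/4$ visits to $\Lambda_k$. So the rate is at least
$$\frac{1-4(C_*+1)\mu(\Lambda_k)}n,$$
which is positive for large $k$. This proves the claim.

By Lemma 7 there are $\lambda>0$ and $L$ such that $V(x,m)>\lambda m$ on $Y$ for $L\le m<2L$. These inequalities persist on a neighbourhood of $Y$. As $U$ includes more sinks and sources, $X$ decreases to $Y$. So finitely many suffice to put $X$ in this neighbourhood, and superadditivity gives (a).

Include also all sinks and sources of period less than $L$. The remaining orbits of period less than $L$ are finitely many hyperbolic saddles. Decreasing $\lambda$ gives (b). ∎

**Lemma 9 (retaining growth).** *Given $t$ and $\eta>0$, there is $N_0=N_0(d,K,t,\eta)$ with the following property. If $f$ is admissible, $\|Df^{\pm1}\|<K$, and $m_N(f)>\lambda$ for some multiple $N$ of $N_0$, then $f$ is $(t,\lambda-\eta)$-good.*

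*Proof.* Fix $n\ge n_0$ with $C_*/n<\eta/2$. Cut a segment of length $m$ into blocks $A$ with lengths in $[n,2n)$.

The log-norm of a window of length $N$ is at most $4n\log K$ plus the sum of the log-norms of the blocks it contains. Away from the ends, a block of length $r$ lies in $N-r+1$ windows. Summing over windows gives
$$\sum_A\log\|A^{(\varepsilon)}\|\ge\frac1N\sum_{j<m}\log\|Df^N(f^jx)^{(\varepsilon)}\|-\frac{6n\log K}N\,m-O(N).$$

Require $6n\log K/N_0<\eta/2$. Birkhoff's theorem and Lemma 7 then give (a). Cutting periodically gives (b) for periods $p\ge n$.

For periods $p<n$, require $n!\mid N_0$. Let $B=Df^p(x)^{(\varepsilon)}$ have spectral radius $\varrho$. Schur triangularization gives $\|B^q\|\le C(d,K,n)\,q^d\varrho^q$. Taking $q=N/p$ yields
$$\chi^\varepsilon\ge\lambda-\frac{\log C(d,K,n)+d\log N}{N}\ge\lambda-\eta$$
if $N_0$ is large. ∎

*Proof of the Theorem.* Let $f_0\in\mathcal R$. Take $K>1$ and an arbitrarily small $r\in(0,1)$ such that every $C^1$ map within distance $r$ of $f_0$ is a diffeomorphism with $\|Df^{\pm1}\|<K$. Put $t_j=2^{-j}r/(10K)$.

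Lemma 8 gives $U$ and $\lambda>0$ such that $f_0$ is $(t_0,\lambda)$-good. Put $\eta_j=2^{-j-3}\lambda$. Choose $N_1<N_2<\cdots$ with $N_j\mid N_{j+1}$ and $N_0(d,K,t_j,\eta_j)\mid N_j$.

Apply Proposition 6 and Lemma 9 alternately. We obtain admissible $f_j\in\mathcal R$ with
$$d_1(f_j,f_{j+1})<2Kt_j,\qquad m_{N_j}(f_j)>\lambda-2\sum_{i<j}\eta_i>\lambda/2\quad(j\ge1).$$
They converge in $C^1$ to a diffeomorphism $g$ within $r$ of $f_0$. We make the perturbations so small on $\overline U$ that $g$ is admissible.

We also use the freedom in $d_0$. Once $f_j$ is chosen, we have
$$\frac1{N_i}\int\log\|(Df_j^{N_i})^{(\varepsilon)}\|\,d\mu>\lambda/2\qquad(i\le j,\ \varepsilon=\pm) \tag{6}$$
for all $\mu\in\mathcal M(f_j)$. The integrands are finitely many fixed continuous functions. So there is $r_j>0$ such that (6) holds for all $\mu\in\mathcal M(h)$ whenever $d_0(h,f_j)\le r_j$. We make all later perturbations so $C^0$-small that $d_0(g,f_j)\le r_j$.

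Now let $\mu\in\mathcal M(g)$. In (6), let $j\to\infty$ and then $i\to\infty$. This gives $\chi^\pm(\mu)\ge\lambda/2$. Every other ergodic measure of $g$ is carried by one of the finitely many sinks and sources in $U$. ∎

## 6. Proof of Proposition 4

**Lemma 10.** *Let $f$ be a $C^2$ diffeomorphism whose periodic points are hyperbolic. Let $\mu$ be ergodic with $\chi^+(\mu)=0$. Suppose that $\Lambda=\operatorname{supp}\mu$ has a dominated splitting $E\oplus F$ with $\dim F=1$. Then $\Lambda$ is a normally attracting, cyclically permuted finite union of $C^1$ circles.*

### Preliminaries

Let $\|Df^{\pm1}\|<K$, and write $D_n(x)=\|Df^n|F_x\|$ for $n\in\mathbb Z$. Birkhoff sums of a mean-zero function over an ergodic measure return arbitrarily near zero infinitely often, almost surely [A]. Hence
$$\text{for $\mu$-a.e. }x,\text{ neither }D_n(x)\text{ nor }D_{-n}(x)\text{ tends to }0\text{ as }n\to+\infty. \tag{7}$$

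Choose an adapted metric [Go], so that $\|Df|E_x\|\le e^{-4a}D_1(x)$ for some $a>0$. On a $\delta_0$-neighbourhood of $\Lambda$ take thin cone fields about $E$ and $F$, invariant backward and forward respectively. We may assume the following at points within $\delta_0$ of $x\in\Lambda$: the map $Df$ stretches vectors of the $E$-cone by at most $e^a\|Df|E_x\|$, and vectors of the $F$-cone by $D_1(x)$ up to a factor $e^{a/2}$.

By [HPS, Theorem 5.5] there is a continuous, locally invariant family of $C^1$ arcs $P(x)\ni x$, $x\in\Lambda$, tangent to the $F$-cone. Let $P_r(x)$ be the subarc of radius $r$. Fix $\delta<1$ much smaller than $\delta_0/K$ and than the scale of local invariance.

**Distortion.** Suppose the orbits of $y,z$ stay near $\Lambda$ and near each other for $n$ steps. For unit vectors $v,v'$ in their $F$-cones,
$$\left|\log\frac{|Df^n(y)v|}{|Df^n(z)v'|}\right|\le C\Big(1+\sum_{j<n}d(f^jy,f^jz)\Big),\qquad\|Df^n(y)\|\le C|Df^n(y)v|. \tag{8}$$
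Indeed, an iterate $Df^q$ contracts the projectivized $F$-cone, and $Df$ is Lipschitz. So the angles between the iterated vectors satisfy $\angle_{j+q}\le\frac12\angle_j+C\,d(f^jy,f^jz)$. Summing gives the first estimate. The second follows from domination.

**Slabs.** Let $x\in J\subset P(x)$ be an arc. Suppose that $|f^jJ|\le\delta$ and $D_j(x)\le e^{aj}$ for $0\le j\le n$. Define
$$S(J,n)=\{y:\ \exists z\in J,\ d(f^jy,f^jz)\le\delta e^{-aj}\text{ for }0\le j\le n\}.$$
Then, with $c>0$ independent of $x,J,n$,
$$\operatorname{vol}S(J,n)\ge c|J|. \tag{9}$$

To see this, let $\pi$ be the $F$-coordinate in an exponential chart at $f^nx$. Consider $\psi=\pi\circ f^n$ on the open set of points that follow $x$ within $\delta_0$ for $n$ steps. Its level sets and their first $n$ images are tangent to the $E$-cone, so $f^j$ contracts them by at least $e^{-aj}$. Hence the level set through $z\in J$ contains a disc of radius $\delta$ lying in $S(J,n)$. On this disc, (8) gives $|\nabla\psi|\le C|(\psi|_J)'(z)|$. The coarea formula gives (9).

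### Step 1. Every $x\in\Lambda$ has $\sum_{n\ge0}D_n(x)=\infty$

Suppose the sum is finite. Let $\rho_n$ be the largest distance from $f^nx$ to a point of $f^nB(x,\rho)$. As long as $\sum_{j<n}\rho_j\le\delta$, estimate (8) gives $\rho_n\le C\rho D_n(x)$. For small $\rho$, induction shows that this holds for all $n$. By (8), $D_n\to0$ on $\Lambda\cap B(x,\rho)$, contradicting (7).

By compactness,
$$\Xi(T):=\min_{x\in\Lambda}\sum_{0\le i<T}D_i(x)\longrightarrow\infty\quad\text{as }T\to\infty.$$

### Step 2. Every nonperiodic $b\in\Lambda$ has $\sum_{n\ge0}D_{-n}(b)=\infty$

Suppose the sum is finite. The same induction, applied backward along the plaques, shows that $\sum_{j\ge0}|f^{-j}P_r(b)|\to0$ as $r\to0$.

Fix $I=P_r(b)$ for which this sum is less than $\delta/K$ and $I\cap f^{-q}I=\emptyset$ for all $q\ge1$. The second condition can be achieved as follows. An intersection forces $d(f^{-j}b,f^{-j-q}b)\to0$, so the $\alpha$-limit set of $b$ consists of periodic points. Then the strict backward orbit of $b$ stays away from $b$, and a smaller $r$ works.

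For $x\in\Lambda$ near $b$, put
$$J_j=f^{-j}P_r(x),\qquad l_j=|J_j|,\qquad u_j=D_{-j}(x),\qquad L_n=\sum_{j\le n}l_j .$$
Let $C_a=(1-e^{-a/2})^{-1}$ and $C_0=C_a(1+\operatorname{vol}(M)/c)$. We prove, for all $x$ close enough to $b$, that
$$l_n\le\delta/K,\qquad L_n\le2C_0\qquad\text{for all }n. \tag{10}$$
By (8), this makes $\sum u_j$ finite on a neighbourhood of $b$ in $\Lambda$, contradicting (7).

**Constants.** Let $\Delta$ bound the distortion factors supplied by (8) below when $L_n\le2C_0+1$. It does not depend on the following choices.

1. Choose $T$ with $C_a\Delta^2(2C_0+1)^2\le2r\,C_0\,\Xi(T)$.
2. Choose $\zeta>0$ such that the $\zeta$-neighbourhood of $I$ is disjoint from its first $T$ iterates.
3. Choose $T'\ge T$ with $\Delta(2C_0+1)/\Xi(T')<\min(\zeta/2,\delta/K)$.
4. Choose $m\ge T'$ such that $2\delta e^{-am}$ is less than $\zeta/4$ and less than $\operatorname{dist}(I,f^{-k}I)$ for $1\le k\le T'$.
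5. Take $x$ so close to $b$ that $L_m<\delta/K$, that $J_0$ lies within $\zeta/4$ of $I$, and that $\operatorname{dist}(J_0,J_k)>2\delta e^{-am}$ for $1\le k\le T'$.

**Induction.** Statement (10) holds for $n\le m$. Let $n>m$ and assume it for smaller indices. Then $l_j\le\delta$ for $j\le n$, and $L_n\le2C_0+1$. By (8),
$$\Xi(s)\,l_k\le\Delta\sum_{k-s<j\le k}l_j\qquad(s\le k\le n). \tag{11}$$
With $s=T'$, this gives $l_k<\min(\zeta/2,\delta/K)$ for $T'\le k\le n$. This proves the first half of (10).

Call $k\in[1,n]$ a *return* if $\operatorname{dist}(J_k,J_0)\le2\delta e^{-am}$. A return exceeds $T'$, and $f^{-k}x$ lies within $\zeta$ of $I$. So returns are more than $T$ apart, and (11) gives
$$\sum_{\text{returns }k}l_k\le\Delta L_n/\Xi(T). \tag{12}$$

Call $j$ a *record* if $u_je^{aj}\ge u_ie^{ai}$ for all $i\le j$. If $i$ is the last record not exceeding an index $j$, then $l_j\le e^{-a(j-i)/2}l_i$. Hence
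$$L_n\le C_a\sum_{\text{records }j\le n}l_j .$$
At a record $j$, estimate (9) applies to $S_j=S(J_j,j)$.

Call a record $j\ge m$ *fresh* if $S_j$ is disjoint from $S_i$ for all records $i\in[m,j)$. The fresh slabs are pairwise disjoint, so the fresh records contribute at most $\operatorname{vol}(M)/c$.

If a record $j\ge m$ is not fresh, choose a record $i\in[m,j)$ with $S_i\cap S_j\ne\emptyset$, and put $k=j-i$. Applying $f^i$ to a common point shows that $k$ is a return. Also,
$$d(f^{s-i}x,f^{s-j}x)\le l_{i-s}+l_{j-s}+2\delta e^{-as}\qquad(0\le s\le i).$$
By (8), $u_j$ is comparable to $u_iu_k$, and hence $l_j\le\Delta\,l_il_k/l_0$. Here $l_0=2r$. Summing over the pairs $(i,k)$ and using (12), we get
$$L_n\le C_a\Big(1+\frac{\operatorname{vol}M}c+\frac{\Delta^2L_n^2}{2r\,\Xi(T)}\Big)\le2C_0 .$$
This proves (10) and completes Step 2.

### Step 3. $\Lambda$ has no periodic points, and all its measures have $\chi^+=0$

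The measure $\mu$ is not periodic, so $\Lambda$ contains no sink. Thus no ergodic measure on $\Lambda$ has $\chi^+<0$.

Suppose $\Lambda$ contains another periodic orbit. Typical orbits come arbitrarily close to it and then leave a fixed neighbourhood of it. A limit of their exit points is a nonperiodic point of $\Lambda$ on its unstable manifold. This contradicts Step 2.

A typical point of a nonperiodic ergodic measure with $\chi^+>0$ also contradicts Step 2.

### Step 4. $\Lambda$ is a union of circles

By Step 3, $\frac1n\log D_n\to0$ uniformly, so $E$ is uniformly contracted. By Ruelle's inequality and the variational principle, $f|\Lambda$ has zero topological entropy.

Let $\Lambda'\subset\Lambda$ be minimal. It suffices to show that $\Lambda'$ is a finite union of $C^1$ circles tangent to $F$. For then it is an attractor that meets $\operatorname{supp}\mu$, and so equals $\Lambda$.

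Let $W_r(y)$, for $y\in\Lambda'$, be the local strong stable discs, defined with a metric in which $f$ contracts them by a factor $\vartheta<1$. They have codimension one. We record two facts.

*Their holonomies are uniformly Lipschitz.* Take two short arcs in the $F$-cone joining the same two discs. After $n$ iterates, corresponding endpoints are within $2r\vartheta^n$ of each other. Iterate until the longer arc has length at least a large constant times $r\vartheta^n$. Up to that time (8) bounds the distortion, and the time is finite because $D_n$ is subexponential. At that time the lengths are comparable. So they were comparable initially.

*Each set $\Lambda'\cap W_r(y)$ has box dimension zero.* By zero entropy, $\Lambda'$ is covered by $e^{o(n)}$ sets whose first $n$ backward iterates have small diameter. Two points of $W_r(y)$ in one such set stay on a common local stable disc under these iterates. So they are at distance $O(\vartheta^n)$.

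**(i) There are no gaps.** Call $b\in\Lambda'$ a *gap point* if, for some $r>0$, a nontrivial arc $I_0\subset P(b)$ starting at $b$ meets $\bigcup_{y\in\Lambda'}W_r(y)$ only at $b$.

Suppose $b$ is a gap point. Take $\delta'\ll\min(r,\delta)$ and assume $|I_0|\le\delta'$. Let $I_{j+1}$ be $f^{-1}I_j$, truncated to length at most $\delta'$. Then $I_j$ meets the union of the discs only at $f^{-j}b$.

Cover $\Lambda'$ by finitely many balls of radius $\delta'$. In each ball, project the points $f^{-j}b$ along their discs to a fixed transversal. The projections are distinct, since otherwise $\Lambda'$ would contain a periodic orbit. By Lipschitz holonomy, each has a one-sided interval of length $c'|I_j|$ containing none of the others. These intervals have multiplicity at most two, so $\sum|I_j|<\infty$.

Thus truncation eventually stops, and (8) gives $\sum D_{-j}(b)<\infty$. This contradicts Step 2.

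**(ii) Projection along the stable discs is locally open on $\Lambda'$.** Let $y\in\Lambda'$, and choose coordinates that flatten $W_r(y)$. By the dimension estimate, there are arbitrarily small boxes $Q=D\times I$ about $y$, with $D$ a ball in $W_r(y)$, such that $\partial D\times I$ misses $\Lambda'$.

Suppose the projection of $\Lambda'\cap Q$ to $P(y)$ is not a neighbourhood of $y$. Then it has an endpoint of a complementary interval arbitrarily close to $y$. A point of $\Lambda'\cap Q$ over such an endpoint lies in the interior of $Q$, so it is a gap point. This contradicts (i).

**(iii) Each strong stable manifold meets $\Lambda'$ at most once.** Otherwise there are distinct $x,y\in\Lambda'$ very close together on one stable disc. By (ii) at $y$, every point of $\Lambda'$ near $x$ has a partner in $\Lambda'$ near $y$ on its stable disc. By minimality and forward iteration, every $z\in\Lambda'$ has a partner at stable distance in a fixed interval $[s',s]$, where $0<s'<s$ and $s$ is small.

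Choose $p$ with $s\vartheta^p/(1-\vartheta^p)<s'/4$. Give each point $z$ two children: $f^{-p}z$ and its partner. After $n$ generations we have $2^n$ points. Any two of them are separated by at least $s'/4$ at some time in $[0,np]$. This contradicts zero entropy.

By (ii) and (iii), $\Lambda'$ is a compact topological one-manifold. The theorem of Bonatti and Crovisier [BC] says that a compact invariant set with a partially hyperbolic splitting $E^{ss}\oplus F$ that satisfies (iii) lies in a $C^1$ submanifold tangent to $F$. So $\Lambda'$ is a finite union of $C^1$ circles tangent to $F$. They are cyclically permuted by minimality, and normally attracting by domination. This proves Lemma 10. ∎

### Conclusion

Let $\mathcal G$ be the set of diffeomorphisms whose periodic points are hyperbolic and dense in the nonwandering set. It is residual, by the theorems of Kupka–Smale and Pugh. Let $\Lambda^\ell(g)$ be the set of points whose full derivative string is $\ell$-dominated.

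Fix $\ell$ and a $C^2$ Kupka–Smale diffeomorphism $f$. We claim that no $g\in\mathcal G$ close enough to $f$ has an ergodic measure on $\Lambda^\ell(g)$ with $\chi^+=0$. Such $f$ are $C^1$-dense, so intersecting over $\ell$ then proves Proposition 4.

Suppose $g_k\to f$, with $g_k\in\mathcal G$, and suppose $g_k$ has such a measure $\mu_k$. We may assume $\mu_k\to\mu$. The splittings converge, so $\mu$ is carried by $\Lambda^\ell(f)$ and $\int\log D_1\,d\mu=0$.

The measure $\mu$ gives no mass to a sink. Otherwise, for large $k$, $\mu_k$ would be carried by the continuation of that sink. Hence almost every ergodic component of $\mu$ has $\chi^+\ge0$, and therefore $\chi^+=0$.

By Lemma 10, $\operatorname{supp}\mu$ contains a normally attracting cycle of circles. This cycle persists under $C^1$ perturbation, as the maximal invariant set of a trapping neighbourhood [HPS, Theorem 4.1]. For large $k$, the measure $\mu_k$ gives positive mass to that neighbourhood, so it is carried by the continued cycle.

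Since $g_k\in\mathcal G$, the continued cycle contains a periodic point. All its ergodic measures are therefore periodic, and hence hyperbolic. This contradicts $\chi^+(\mu_k)=0$. ∎
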